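\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref, enumitem}
\usepackage[centering]{geometry}

\newcommand{\dd}{\, d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\title{M\"obius disjointness for continuous skew products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of de Faveri's theorem that $C^{1+\eps}$ skew products on $\T^2$ over circle rotations satisfy Sarnak's conjecture. The proof uses neither rigidity nor Diophantine approximation, and it applies to every continuous skew product.
\end{abstract}

\maketitle

\section{Introduction}

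A homeomorphism $T$ of a compact metric space $X$ is called \textit{M\"obius disjoint} if
\begin{equation*}
    \sum_{n \leq N} \mu(n) f(T^n x) = o(N) \quad \text{as } N \to \infty
\end{equation*}
whenever $f \in C(X)$ and $x \in X$. Sarnak \cite{sarnak} conjectured that zero topological entropy is enough for this. A much-studied test case is that of the \textit{Anzai skew products}
\begin{equation*}
    T_{\alpha, \phi}(x, y) := (x + \alpha, y + \phi(x))
\end{equation*}
on $\T^2$, where $\T := \R/\Z$, $\alpha \in \R$, and $\phi: \T \to \T$ is continuous. These maps have zero entropy, yet their ergodic averages may fail to converge \cite{furstenberg}.

Ku{\l}aga-Przymus and Lema\'nczyk \cite{KL} settled three cases: rational $\alpha$, Lipschitz $\phi$ of non-zero degree, and $\phi \in C^{1+\eps}$ with generic $\alpha$. Results valid for every $\alpha$ were obtained by Liu and Sarnak \cite{LS} (analytic $\phi$, under a condition on the Fourier coefficients), Wang \cite{wang} (analytic $\phi$), Huang, Wang, and Ye \cite{HWY} ($\phi \in C^\infty$), and Kanigowski, Lema\'nczyk, and Radziwi{\l}{\l} \cite{KLR} ($\phi \in C^{2+\eps}$ of mean zero).

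De Faveri \cite{dF} then reached all $\phi \in C^{1+\eps}$. His proof quotes \cite{KL} for rational $\alpha$ and for non-zero degree. In the remaining case it derives a polynomial rate of rigidity from continued fraction estimates and applies the criterion of \cite{KLR}, which rests on an extension of the Matom\"aki--Radziwi{\l}{\l} theorem to short arithmetic progressions.

For continuous $\phi$, Huang, Tan, and Xu \cite{HTX} proved the logarithmically averaged conjecture. With ordinary averages, Chang, Wang, and Zhou \cite{CWZ} recently treated certain H\"older maps of degree zero, and recorded the H\"older case of non-zero degree as open. The two-point Chowla and Elliott conjectures, whose proofs are announced in the long preprint \cite{openai}, would give another way of passing from rigidity to disjointness. We make no use of them.

We prove the following statement, which contains \cite[Theorem 1]{dF}.

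\begin{theorem}\label{main_thm}
    The skew product $T_{\alpha, \phi}$ is M\"obius disjoint for every $\alpha \in \R$ and every continuous $\phi: \T \to \T$. In particular, this holds for $\phi$ of class $C^{1+\eps}$, for any $\eps > 0$.
\end{theorem}

Only two arithmetic facts are needed, both standard and both stated in Section~\ref{reduction_section}: the K\'atai--Bourgain--Sarnak--Ziegler (KBSZ) criterion, and the qualitative, fixed-frequency case of an estimate of Matom\"aki, Radziwi{\l}{\l}, and Tao. Each character of $\T^2$ gives rise to a cocycle. If this cocycle is measurably cohomologous to a constant, the second fact applies directly. We show that in every other case the KBSZ criterion applies.

The idea is that the criterion compares a function of $px$ with a function of $qx$, and such a comparison only detects the frequencies of the first function that are divisible by $q$. For a fixed function, just the zero frequency survives as $q \to \infty$. Our functions are not fixed, since time goes to infinity before $q$ does. However, the resulting bound is an atom of a positive measure, and the mass of a point is upper semicontinuous under weak convergence. This lets us exchange the two limits.

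Several ingredients come from earlier work. The reduction of the KBSZ criterion to the cocycle $v$ of Section~\ref{proof_section} is used in \cite{KL}. Our key lemma is a form of the asymptotic orthogonality of powers introduced in \cite{ALR}, which was verified in \cite{KL2} for $C^{1+\eps}$ cocycles and generic $\alpha$. Short exponential sums were first applied to skew products in \cite{wang}, and Case 2 below is an instance of the known disjointness for discrete spectrum \cite{HWZ, HWY}. Comparing a cocycle with its translates is a classical device, familiar from the work of Conze and Lesigne \cite{CL}. What is new, to our knowledge, is Lemma~\ref{key_lemma} for arbitrary cocycles, together with its proof.

\subsection*{Notations}
We put $e(x) := e^{2\pi i x}$ and write $\E_{n \leq N}$ for the average over the integers $1 \leq n \leq N$. Norms and the words ``almost everywhere'' refer to Lebesgue measure on $\T$, and $\widehat{f}(k) := \int_\T f(x) e(-kx) \dd x$. The letters $p$ and $q$ denote primes.

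\section{Reduction of Theorem~\ref{main_thm} to an orthogonality result}\label{reduction_section}

Fix $\alpha$. By a \textit{cocycle} we mean a continuous function $u$ on $\T$ with $|u| = 1$. For $n \geq 0$ set
\begin{equation*}
    u_n(x) := \prod_{0 \leq j < n} u(x + j\alpha), \quad \text{so that} \quad u_{n+h}(x) = u_n(x)\, u_h(x + n\alpha).
\end{equation*}
Replacing $n$ by $n + h$ changes the average over $n \leq N$ of a bounded sequence by $O(h/N)$. Hence, for any bounded sequence $c(n)$ and any $H \geq 1$,
\begin{equation}\label{shift_eq}
    \limsup_{N \to \infty} \Big| \E_{n \leq N} c(n) u_n(0) \Big| \leq \limsup_{N \to \infty} \E_{n \leq N} \Big| \E_{h \leq H} c(n+h) u_h(n\alpha) \Big|.
\end{equation}
We call $u$ a \textit{quasi-coboundary} if there are $\beta \in \T$ and a measurable $g$ with $|g| = 1$ such that
\begin{equation}\label{coboundary_eq}
    u(x) = e(\beta)\, g(x + \alpha)\, \overline{g(x)} \quad \text{almost everywhere.}
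\end{equation}

Everything hinges on the next lemma, which is proved in Section~\ref{proof_section}.

\begin{lemma}\label{key_lemma}
    Let $\alpha$ be irrational and let $u$ be a cocycle that is not a quasi-coboundary. Then there are numbers $\eta_q$, tending to $0$ as $q \to \infty$, such that for all primes $p \neq q$,
    \begin{equation*}
        \rho(p, q) := \limsup_{N \to \infty} \Big| \E_{n \leq N} u_{pn}(0)\, \overline{u_{qn}(0)} \Big| \leq \eta_q.
    \end{equation*}
\end{lemma}

The two arithmetic inputs are as follows.

\begin{proposition}[KBSZ criterion \cite{katai, BSZ}, as stated in {\cite[Proposition 1]{ALR}}]\label{kbsz_prop}
    If a bounded sequence $F(n)$ of complex numbers satisfies
    \begin{equation*}
        \limsup_{\substack{p, q \to \infty \\ p \neq q}} \ \limsup_{N \to \infty} \Big| \E_{n \leq N} F(pn) \overline{F(qn)} \Big| = 0,
    \end{equation*}
    then $\E_{n \leq N} \mu(n) F(n) \to 0$ as $N \to \infty$.
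\end{proposition}

\begin{proposition}[Matom\"aki--Radziwi{\l}{\l}--Tao {\cite[Theorem 1.7 and (1.12)]{MRT}}]\label{mrt_prop}
    For each fixed $\theta \in \T$,
    \begin{equation*}
        \lim_{H \to \infty} \limsup_{N \to \infty} \E_{n \leq N} \Big| \E_{h \leq H} \mu(n+h) e(h\theta) \Big| = 0.
    \end{equation*}
\end{proposition}

\begin{proof}[\bf Proof of Theorem~\ref{main_thm}]
    Trigonometric polynomials are dense in $C(\T^2)$, so it suffices to treat $f(x, y) = e(ax + by)$ with $a, b \in \Z$. For any point $(x_0, y_0)$ we have
    \begin{equation*}
        f(T_{\alpha, \phi}^n(x_0, y_0)) = f(x_0, y_0)\, u_n(0), \quad \text{where} \quad u(x) := e(a\alpha + b\phi(x_0 + x)).
    \end{equation*}
    We must therefore show that $\E_{n \leq N} \mu(n) u_n(0) \to 0$.

    \smallskip
    \noindent\textbf{\textit{Case 1:}} \textit{$\alpha$ is irrational and $u$ is not a quasi-coboundary.}
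    Apply Lemma~\ref{key_lemma} and Proposition~\ref{kbsz_prop} with $F(n) = u_n(0)$.

    \smallskip
    \noindent\textbf{\textit{Case 2:}} \textit{$\alpha$ is irrational and \eqref{coboundary_eq} holds.}
    Given $\delta > 0$, Fej\'er's theorem provides a trigonometric polynomial $Q$ with $|Q| \leq 1$ and $\Vert g - Q \Vert_1 \leq \delta$. Since $u_h(x) = e(h\beta) g(x + h\alpha) \overline{g(x)}$ almost everywhere, the continuous functions
    \begin{equation*}
        R_h(x) := u_h(x) - e(h\beta)\, Q(x + h\alpha)\, \overline{Q(x)}
    \end{equation*}
    satisfy $\Vert R_h \Vert_1 \leq 2\delta$ for all $h$. Expanding $Q(n\alpha + h\alpha)$ gives
    \begin{equation*}
        \Big| \E_{h \leq H} \mu(n+h) u_h(n\alpha) \Big| \leq \E_{h \leq H} |R_h(n\alpha)| + \sum_k |\widehat{Q}(k)| \, \Big| \E_{h \leq H} \mu(n+h) e(h(\beta + k\alpha)) \Big|.
    \end{equation*}
    Average over $n \leq N$, let $N \to \infty$, and then let $H \to \infty$. The first term on the right contributes at most $2\delta$, by equidistribution of $n\alpha$. The finite sum over $k$ contributes zero, by Proposition~\ref{mrt_prop}. So \eqref{shift_eq} yields $\limsup_N |\E_{n \leq N} \mu(n) u_n(0)| \leq 2\delta$, and $\delta$ is arbitrary.

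    \smallskip
    \noindent\textbf{\textit{Case 3:}} \textit{$s\alpha \in \Z$ for some integer $s \geq 1$.}
    Here $u_{s+n}(0) = u_s(0) u_n(0)$. If $e(s\beta) = u_s(0)$, then $e(-n\beta) u_n(0)$ is periodic in $n$, so $u_n(0)$ is a finite linear combination of sequences $e(n\theta)$. For each of these, $\E_{n \leq N} \mu(n) e(n\theta) \to 0$ by Proposition~\ref{mrt_prop} and \eqref{shift_eq}, applied to the constant cocycle $e(\theta)$.
\end{proof}

\section{Spectral measures and a bound for averages}\label{spectral_section}

From now on $\alpha$ is irrational. A cocycle $u$ defines a unitary operator $Uf(x) := u(x) f(x + \alpha)$ on $L^2(\T)$, with $U^n 1 = u_n$. Let $\sigma_u$ be the spectral measure of the function $1$, that is, the probability measure on $\T$ with
\begin{equation}\label{spectral_eq}
    \int_\T e(n\theta) \dd\sigma_u(\theta) = \int_\T u_n(x) \dd x \quad \text{for all } n \geq 0.
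\end{equation}
We use two standard facts.

\begin{enumerate}[label={(P\arabic*)}]
    \item \label{P1} If $\sigma_u$ has an atom at $\beta$, then \eqref{coboundary_eq} holds with this $\beta$. Indeed, by the spectral theorem $Uf = e(\beta) f$ for some $f \neq 0$. Then $|f|$ is invariant under rotation by $\alpha$, hence constant, and we take $g = \overline{f}/|f|$.
    \item \label{P2} As $H \to \infty$, the averages $\E_{h \leq H} e(h\theta)$ converge pointwise and boundedly to the indicator function of $\{0\} \subset \T$.
\end{enumerate}

\begin{lemma}\label{atom_lemma}
    For every cocycle $v$,
    \begin{equation*}
        \limsup_{N \to \infty} \Big| \E_{n \leq N} v_n(0) \Big|^2 \leq \sigma_v(\{0\}) = \lim_{H \to \infty} \E_{h \leq H} \int_\T v_h(x) \dd x.
    \end{equation*}
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{atom_lemma}]
    The equality follows from \eqref{spectral_eq} and \ref{P2}. By \eqref{shift_eq} with $c = 1$ and equidistribution of $n\alpha$, for every $H$ the left-hand side is at most
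    \begin{equation*}
        \Big\Vert \E_{h \leq H} v_h \Big\Vert_1^2 \leq \Big\Vert \E_{h \leq H} v_h \Big\Vert_2^2 = \int_\T \Big| \E_{h \leq H} e(h\theta) \Big|^2 \dd\sigma_v(\theta).
    \end{equation*}
    This tends to $\sigma_v(\{0\})$ by \ref{P2}.
\end{proof}

\section{Orthogonality of prime dilates: the proof of Lemma~\ref{key_lemma}}\label{proof_section}

\begin{proof}[\bf Proof of Lemma~\ref{key_lemma}]
    For $t \in \T$ consider the cocycle $\Delta_t u(x) := u(x) \overline{u(x + t)}$, and define the probability measure
    \begin{equation*}
        \tau_q := \E_{j \leq q} \sigma_{\Delta_{j/q} u}.
    \end{equation*}
    By \eqref{spectral_eq} and Parseval's identity, for $n \geq 0$ we have
    \begin{equation}\label{tau_eq}
        \int_\T e(n\theta) \dd\tau_q(\theta) = \E_{j \leq q} \int_\T u_n(x)\, \overline{u_n(x + j/q)} \dd x = \sum_{k \in \Z} |\widehat{u_n}(qk)|^2.
    \end{equation}
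    We show that $\eta_q := \tau_q(\{0\})^{1/4}$ works. In the first two steps, $p \neq q$ are fixed.

    \smallskip
    \noindent\textbf{\textit{Step 1:}} \textit{$\rho(p, q)^4 \leq \tau_q(\{\theta \in \T : p\theta = 0\})$.}

    The cocycle $v(x) := u_p(px) \overline{u_q(qx)}$ satisfies $v_h(x) = u_{ph}(px) \overline{u_{qh}(qx)}$. As $p$ and $q$ are coprime and $\Vert u_{qh} \Vert_2 = 1$, Parseval and Cauchy--Schwarz give
    \begin{equation*}
        \Big| \int_\T v_h(x) \dd x \Big|^2 = \Big| \sum_{k \in \Z} \widehat{u_{ph}}(qk)\, \overline{\widehat{u_{qh}}(pk)} \Big|^2 \leq \sum_{k \in \Z} |\widehat{u_{ph}}(qk)|^2 = \int_\T e(hp\theta) \dd\tau_q(\theta).
    \end{equation*}
    Hence, by Lemma~\ref{atom_lemma}, Cauchy--Schwarz in $h$, and \ref{P2},
    \begin{equation*}
        \rho(p, q)^4 \leq \limsup_{H \to \infty} \E_{h \leq H} \Big| \int_\T v_h(x) \dd x \Big|^2 \leq \tau_q(\{\theta \in \T : p\theta = 0\}).
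    \end{equation*}

    \smallskip
    \noindent\textbf{\textit{Step 2:}} \textit{If $\beta$ is an atom of $\tau_q$ and $p\beta = 0$, then $\beta = 0$.}

    By \ref{P1}, there are $j$ and a measurable $g$ with $|g| = 1$ such that
    \begin{equation*}
        u(x)\, \overline{u(x + j/q)} = e(\beta)\, g(x + \alpha)\, \overline{g(x)} \quad \text{almost everywhere.}
    \end{equation*}
    Multiply these identities over the points $x + \ell/q$ with $0 \leq \ell < q$. The left-hand sides multiply to $1$, so $G(x) := \prod_{\ell} g(x + \ell/q)$ satisfies $G(x + \alpha) = e(-q\beta) G(x)$. Any $k$ with $\widehat{G}(k) \neq 0$ then has $k\alpha = -q\beta$ in $\T$. Since $\alpha$ is irrational and $\beta$ is rational, $k = 0$. Thus $q\beta = p\beta = 0$, and so $\beta = 0$.

    Steps 1 and 2 together give $\rho(p, q) \leq \eta_q$.

    \smallskip
    \noindent\textbf{\textit{Step 3:}} \textit{$\tau_q(\{0\}) \to 0$ as $q \to \infty$.}

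    For fixed $n \geq 0$ the sequence $\widehat{u_n}$ is square-summable, so as $q \to \infty$ the quantity in \eqref{tau_eq} tends to
    \begin{equation*}
        |\widehat{u_n}(0)|^2 = \int_\T \int_\T e(n(\theta - \theta')) \dd\sigma_u(\theta) \dd\sigma_u(\theta').
    \end{equation*}
    Negative $n$ follow by conjugation. Therefore $\tau_q$ converges weakly to the image $\tau$ of $\sigma_u \times \sigma_u$ under $(\theta, \theta') \mapsto \theta - \theta'$. Since $\{0\}$ is closed,
    \begin{equation*}
        \limsup_{q \to \infty} \tau_q(\{0\}) \leq \tau(\{0\}) = \int_\T \sigma_u(\{\theta\}) \dd\sigma_u(\theta).
    \end{equation*}
    The last integral vanishes: $u$ is not a quasi-coboundary, so $\sigma_u$ has no atoms by \ref{P1}.
\end{proof}

\begin{remark}
    The same proof applies to $(x, y) \mapsto (x + \alpha, y + \phi(x))$ on $\T^d \times K$, where $\alpha$ generates a dense subgroup of $\T^d$, $K$ is a compact metrizable abelian group, and $\phi: \T^d \to K$ is continuous. One replaces $e(by)$ by a character of $K$, lets the frequencies run over $\Z^d$, and replaces the points $j/q$ and $\ell/q$ by the $q^d$ solutions of $qt = 0$ in $\T^d$. Step 2 then gives $q^d\beta = 0$, which still forces $\beta = 0$.
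\end{remark}

\end{document}
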